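\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\qed}{\mbox{}\hfill Q.E.D.\medskip}
\newcommand{\pf}{\noindent Proof: }
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dg}{\mathbf{d}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\emp}{\varnothing}
\newcommand{\preview}[2]{\medskip\noindent{\bf Theorem \ref{#1}} {\em #2}\medskip}

\begin{document}

\title{Every Monotone Notion of Definability is Ramified:\\ Steel's Conjecture for Order Preserving Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kleene's {\em Ramified Analytical Hierarchy} can be started from a real $x$ and continued with stronger logics. Assuming $AD^{+}$ and $DC$, we show that on a cone of $x$ there is one canonical ramified hierarchy, and that every proper monotone notion of relative definability is a level of it. No syntax for the notion need be given. It follows that every order preserving function on the Turing degrees agrees on a cone with a {\em uniformly} invariant function, which is Steel's conjecture for such functions. We also obtain a Posner--Robinson theorem, with the exact set of exceptions, for every jump operator, and in particular for every Spector class.
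\end{abstract}

\section{Introduction}

How much of Kleene's ramified hierarchy is owed to the logic that builds it?\footnote{Keywords: definability, ramified hierarchy, jump operators, determinacy; Classifications: 03E60, 03D28, 03D55.} The question comes from Kennedy's study of the `formalism freeness' of definability \cite{Ken}, and runs parallel to the investigation of $L$ in \cite{KMV}. Welch \cite{W} showed that game quantifiers lead to larger models, among them the minimal projectively correct model of analysis. He also showed that every Spector class has a logic whose ramified hierarchy closes off at the least model of analysis closed under that class.

A Spector class, however, already has a syntax: its sets come with indices. So two things remain to be asked. Are the hierarchies obtained in such ways really different, or are they parts of a single one? And could a notion of definability that is given with no syntax escape them all? We answer both questions, for definability relative to a real $x$ in a cone of Turing degrees.

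Let $\M(x)$ be the set of reals `definable from $x$' in some sense. We ask only that $\M$ be {\em monotone}:
$$x\leq_T y,\quad z\in\M(x),\quad w\leq_T z\oplus y\quad\Longrightarrow\quad w\in\M(y),$$
and {\em proper}: there is a function $h$ with $h(x)\notin\M(x)$ on a cone. In Section 3 we define {\em ramifications}. These are hierarchies of infinitary definitions, each referring only to earlier ones, and they sort reals into levels $P_\alpha(x)$. In this introduction we assume $ZF+DC+AD^{+}$. Granted large cardinals, the results therefore apply to all operators and functions in $L(\mathbb{R})$.

\preview{main}{Every proper monotone operator is, on a cone, a level $P_{\gamma(x)}(x)$ of a ramification.}

By Theorem \ref{unique} any two ramifications have the same levels on a cone, as far as both go, and the step from one principal level to the next is the Turing jump. These levels thus play the part that the master code degrees play for Kleene's hierarchy and for $L$ (\cite{BHP}, \cite{Ho}).

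The principal case is an old problem. A function $f$ on the reals is {\em order preserving} if $x\leq_Ty$ implies $f(x)\leq_Tf(y)$. It is {\em uniformly invariant} if indices witnessing $f(x)\equiv_Tf(y)$ can be given as a function of indices witnessing $x\equiv_Ty$. Steel \cite{St} proved that the uniformly invariant functions above the identity, the {\em jump operators}, are prewellordered on a cone. He conjectured that every degree invariant function agrees in degree, on a cone, with a uniformly invariant one (see also \cite{MSS}). Becker \cite{B} showed that every jump operator other than the identity is, on a cone, the complete $\Gamma(x)$ set of integers for some pointclass $\Gamma$. So the conjecture says that a syntax can always be found.

\preview{steel}{Every order preserving function agrees in degree, on a cone, with a uniformly invariant function.}

Steel's prewellordering, and so Martin's conjecture, passes to these functions as a consequence. The theorem says more, since it identifies them: there are none besides the constants, the identity and the pointclass jumps. Slaman and Steel \cite{SS} made the identification for Borel functions above the identity. Lutz and Siskind \cite{LS} proved that any order preserving function is on a cone constant in degree or above the identity, and we use this to dispose of the first alternative. They have also announced an approach to the non-Borel case through mouse operators \cite{Si}. We use no fine structure.

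\preview{PR}{Let $J$ be order preserving and above the identity. For $x$ in a cone and every real $z$, either $z$ belongs to a level over $x$ which omits $J(x)$, or $J(y)\leq_Tz\oplus y$ for some $y\geq_Tx$, but not both.}

For the Turing jump this goes back to Posner and Robinson \cite{PR}, and for its iterates to Shore and Slaman \cite{ShS}. There are versions for the hyperjump (see \cite{JS}) and for some stronger operators (see \cite{Wo}, \cite{RS}).

The method of Slaman and Steel is to apply such a theorem with $z=f(x)$, since $f(x)\oplus y\leq_Tf(y)$. Beyond the Borel functions there is an obstacle. The level at which $f(y)$ appears depends on $y$, and may have risen in passing from $x$ to $y$. We deal with this by constructing an infinite {\em descending} sequence $y_0\geq_Ty_1\geq_T\cdots$ in which $y_n$ is a Posner--Robinson witness for all reals of all levels over $y_{n+1}$ at once. The level cannot rise at every step from $y_{n+1}$ to $y_n$.

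A single step is a variant of Kumabe--Slaman forcing, and the compactness argument that controls it is adapted from \cite{ShS}. This occupies Sections 3 and 4. The descending iteration is in Section 5. (Illfounded iterations are known for perfect set forcing, see \cite{Ka}, but ours is built differently.) The theorems are proved in Section 6. In Section 7 we return to Spector classes and list some questions.

\section{Monotone operators and enumeration operators}

From now on we work in $ZF+DC+AD$. A {\em real} is an element of $2^\omega$. The parameters $x,y$ range over
$$Y=\omega^\omega\times(\omega^\omega)^\omega,$$
which we identify recursively with Baire space. For $x=(a;g_0,g_1,\ldots)$ we put
$$g\cat x=(a;g,g_0,g_1,\ldots),\qquad Sx=(a;g_1,g_2,\ldots).$$
A set is {\em cofinal} if it meets every cone. We use three standard consequences of $AD$; for the first two, which are Martin's, see \cite{MSS}.

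\begin{itemize}
\item[(F1)] A cofinal degree invariant set contains a cone.
\item[(F2)] If countably many sets cover a cone, then one of them, $A$, contains a uniformly pointed perfect set. Thus there are $\pi:Y\to A$ and a real $b$ with $\pi(x)\equiv_Tx\oplus b$, by indices independent of $x$.
\item[(F3)] A wellorderable set of reals is countable. Hence so is a wellorderable family of closed, or of open, subsets of a Polish space.
\end{itemize}

A subset of $Y$ is {\em $\infty$-Borel} if it occurs in a wellordered sequence of sets, each of which is basic open, or the complement of an earlier one, or a union of earlier ones. A function $h:Y\to2^\omega$ is $\infty$-Borel if each set $\{y\mid\sigma\prec h(y)\}$ is. That all sets are $\infty$-Borel is one of the clauses of $AD^{+}$, and it holds in $L(\mathbb{R})$ if $AD$ does (see \cite{La}). We shall mention this hypothesis wherever it is needed.

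\begin{definition}
A {\em monotone operator} assigns a set of reals $\M(x)$ to each $x$ in some cone, so that $w\in\M(y)$ whenever $x\leq_Ty$, $z\in\M(x)$ and $w\leq_Tz\oplus y$. It is {\em proper} if for some $\infty$-Borel $h$ we have $h(x)\notin\M(x)$ on a cone.
\end{definition}

{\sc Examples: (I)} If $f$ is order preserving and $x\leq_Tf(x)$, take $\M(x)=\{z\mid z\leq_Tf(x)\}$.

{\sc Examples: (II)} Given any class of $\omega$-models of analysis, let $\M(x)$ be the intersection of those which contain $x$. This covers Kleene's model over $x$, and the minimal correct models of \cite{W} over $x$.\medskip

We write $\leq_e$ for enumeration reducibility, $\Psi_e$ for the $e$'th enumeration operator, and $\Phi_e$ for the $e$'th Turing functional. In this context a real, or a point of $Y$, is identified with the set of its initial segments. Thus $A\leq_ez$ says that $A$ is r.e.\ in $z$, and between reals $\leq_e$ is $\leq_T$. Put $A^{+}=\{\langle e,n\rangle\mid n\in\Psi_e(A)\}$ and $A^{-}=\omega\setminus A^{+}$. Then $B\leq_eA$ iff $B\leq_mA^{+}$.

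A function $E:Y\to P(\omega)$ is a {\em uniform operator} if $y\leq_eE(y)$, and $\bigoplus_mE(y_m)\leq_eE(y)$ whenever the sequence $\langle y_m\rangle$ is recursive in $y$. The next lemma is a form of Wadge's, with Steel's device \cite{St} for keeping the players in one degree.

\begin{lemma}\label{wadge}
Let $\langle E_i\rangle$ be a wellordered family of uniform operators. For all $x$ in a cone, and all $i,j$, either $E_i(x)\leq_eE_j(x)$ or $E_j(x)^{-}\leq_eE_i(x)$.
\end{lemma}
\pf Both alternatives depend only on the degree of $x$. If the lemma fails, then on a cone there is a least counterexample $(i(x),j(x))$, and it is degree invariant. Define it arbitrarily off the cone. Let $I$ play a number $m$ followed by $x_1$, and $I\!I$ a number $n$ followed by $x_2$, moving alternately. With $x=x_1\oplus x_2$, player $I\!I$ wins iff
$$m\in E_{i(x)}(x_1)\ \Longleftrightarrow\ n\in E_{j(x)}(x_2)^{+}.$$
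Let $v$ lie in the cone and compute a winning strategy. If the strategy is for $I\!I$, let $I$ play $(m,v)$ for each $m$. The replies are uniformly recursive in $v$, and always $x\equiv_Tv$. So $E_{i(v)}(v)\leq_eE_{j(v)}(v)$. If it is for $I$, let $I\!I$ play $(n,v)$ for each $n$. In the same way $E_{j(v)}(v)^{-}\leq_eE_{i(v)}(v)$. Either is a contradiction. \qed

\section{Ramifications}

Let $\langle E_\eta\mid\eta<\theta\rangle$ be a sequence of functions from $Y$ to $P(\omega)$. One should think of $E_\eta(y)$ as the existential theory of the $\eta$'th stage over $y$. We need some vocabulary.

An {\em atom} is a pair $(\eta,n)$. It is true of $y$ if $n\in E_\eta(y)$. A {\em formula} is a pair $u=(F,W)$, where $F\subseteq\theta$ is finite and nonempty and $W$ is an r.e.\ family of finite subsets of $F\times\omega$. We call $F$ its {\em support} and $\max F$ its {\em rank}. We write $y\models u$ if some $D\in W$ consists of atoms true of $y$. Atoms count as formulae, and formulae are closed under finite conjunction and disjunction. The set of formulae is wellorderable. $E_F(y)$ is the join of the $E_\eta(y)$ for $\eta\in F$.

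Let $\C_\eta$ be the family of sets $\{y\mid y\not\models u\}$, for $u$ of rank at most $\eta$. For $\eta\leq\theta$ let $\T_\eta$ be the topology on $Y$ generated by the usual one together with $\bigcup_{\zeta<\eta}\C_\zeta$.

The {\em rank} $\rk_x(z)$ of a real $z$ over $x$ is the least $\eta$, if there is one, with $z\leq_eE_\eta(x)$. A {\em name} of rank $\eta$ is a pair $\nu=(\eta,e)$. It {\em enumerates} at $x$ the set of binary strings $\Psi_e(E_\eta(x))$. It is {\em legal} at $x$ if that set is a real of rank exactly $\eta$ over $x$, which we then call $\nu(x)$. Let $L_\nu$ be the set of $x$ at which $\nu$ is legal.

\begin{definition}
The sequence is a {\em hierarchy} if there is a recursive function $c$ such that for each $\eta<\theta$:
\begin{itemize}
\item[(H1)] Every atom of rank $\eta$ defines a $\T_\eta$-open set.
\item[(H2)] A recursive list of atoms of rank $\eta$ defines the basic open subsets of $Y$. Whenever $\Phi_e(y)\in Y$, we have $n\in E_\eta(\Phi_e(y))$ iff $c(e,n)\in E_\eta(y)$.
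\item[(H3)] If $\eta=\zeta+1$, then $E_\zeta(y)^{+}$ and $E_\zeta(y)^{-}$ are many-one reducible to $E_\eta(y)$, by reductions independent of $y$.
\item[(H4)] If $\eta=\zeta+1$ and $\nu$ has rank $\zeta$, then some atom of rank $\eta$ defines $Y\setminus L_\nu$.
\end{itemize}
A point $x$ is {\em good} if for every finite nonempty $F\subseteq\theta$ there is $\xi\leq\max F$ with $E_F(x)\leq_eE_\xi(x)$.
\end{definition}

In a hierarchy the members of $\C_\eta$ are $\T_\eta$-closed, and they form a base of clopen sets for $\T_{\eta+1}$. By (H2) each $E_\eta$ is a uniform operator, ranks over $x$ depend only on the degree of $x$, and each $\Phi_e$ is $\T_\eta$-continuous on its domain. If $x$ is good, a real that is $\leq_eE_F(x)$ has rank at most $\max F$.

\begin{lemma}\label{good}
In any hierarchy all $x$ in some cone are good. If $x$ is good and some real has rank $\eta$ over $x$, then $E_\zeta(x)\leq_eE_\eta(x)$ for all $\zeta<\eta$.
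\end{lemma}
\pf Take $x$ in the cone of Lemma \ref{wadge}, and $\zeta<\eta$. Either $E_\zeta(x)\leq_eE_\eta(x)$, or $E_\eta(x)^{-}\leq_mE_\zeta(x)^{+}$. In the second case $E_\eta(x)^{+}\leq_mE_\zeta(x)^{-}$, so by (H3) both $E_\zeta(x)$ and $E_\eta(x)$ are $\leq_eE_{\zeta+1}(x)$. Goodness follows by induction on the size of $F$. For the last assertion take $F=\{\zeta,\eta\}$; the corresponding $\xi$ can only be $\eta$. \qed

We now attach a forcing to each $x$. Regard every natural number as a pair $(\sigma,n)$ with $\sigma\in2^{<\omega}$. Such an {\em entry} is said to {\em lie on} a real $z$ if $\sigma\prec z$. A {\em condition over $x$} is a triple $r=(s,B,P)$, where the {\em stem} $s$ is a finite sequence of entries, $B$ and $P$ are disjoint finite sets of reals, and each member of $P$ has a rank over $x$. The reals in $B$ are {\em barred}, and those in $P$ are {\em protected}. The stems will build a sequence $g$. No further entries may lie on a barred real, while those on a protected real of rank $\eta$ are to enumerate $E_\eta(g\cat x)$.

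Let $r\res\eta$ result from deleting from $P$ the reals of rank greater than $\eta$. For $Z\subseteq P$ let $r^Z=(s,B\cup Z,P\setminus Z)$. A {\em type} is a pair $t=(s,K)$ with $K\subseteq2^\omega$ clopen, and $r$ {\em has type} $t$ if its stem is $s$, $B\subseteq K$ and $P\cap K=\emp$. There are countably many types, and each condition has at least one.

\begin{definition}\label{forcing}
Let $r=(s,B,P)$ and $r'=(s',B',P')$ be conditions over $x$.
\begin{itemize}
\item[(a)] $r$ {\em verifies} a $\T_\eta$-open set $O$ {\em at rank $\eta$} if there are $m<\omega$ and finitely many formulae $u_i$ of rank less than $\eta$, each refuted by $r$, such that $g\cat x'\in O$ whenever $s\prec g$, $x\res m\prec x'$, and $g\cat x'$ satisfies no $u_i$. It verifies an atom $(\eta,n)$ if it verifies at rank $\eta$ the set that this atom defines. It verifies $(F,W)$ if it verifies all the atoms in some $D\in W$.
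\item[(b)] $r'\leq r$ if $s\subseteq s'$, $B\subseteq B'$, $P\subseteq P'$, no new entry (one added after $s$) lies on a member of $B$, and whenever a new entry $(\sigma,n)$ lies on $z\in P$, the condition $r'$ verifies $(\rk_x(z),n)$. We say that this atom is {\em demanded} by the entry.
\item[(c)] $r$ {\em refutes} a formula $u$ of rank $\eta$ if no $r'\leq r\res\eta$ verifies $u$.
\end{itemize}
\end{definition}

This is a recursion on rank: refutation at $\eta$ is defined from verification at ranks $\leq\eta$, and that from refutation below $\eta$. Refutation at rank $\eta$ ignores protected reals of rank $>\eta$, and verification at rank $\eta$ ignores those of rank $\geq\eta$. In particular verification at rank $\eta$ makes sense as soon as $\langle E_\zeta\mid\zeta<\eta\rangle$ is given.

\begin{lemma}\label{persist}
Verification and refutation persist to extensions, and $\leq$ is transitive. Two conditions of the same type have a common extension of that type.
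\end{lemma}
\pf Suppose refutations of rank below $\eta$ persist. Then so do verifications at ranks $\leq\eta$. Hence $r''\leq r'\leq r$ implies $r''\leq r$ when $r=r\res\eta$. As $r'\leq r$ implies $r'\res\eta\leq r\res\eta$, refutations of rank $\eta$ persist. For the last claim keep the stem and take unions in the other two coordinates. \qed

A ramification is a hierarchy which contains its own forcing relation. Say that $x$ is {\em good below $\eta$} if it is good for $\langle E_\zeta\mid\zeta<\eta\rangle$. A {\em top list for $\eta$} is a finite list of names of rank $\eta-1$, given by their indices; it is empty if $\eta$ is not a successor. A condition over $x$ {\em respects} such a list if each of its protected reals of rank $\eta-1$ is named in it.

\begin{definition}
A hierarchy is a {\em ramification} if there are recursive functions $d,d'$ such that for each $\eta<\theta$, each $x$ good below $\eta$, each type $t$ and each $n$:
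\begin{itemize}
\item[(R1)] If $\vec\nu$ is a top list for $\eta$, legal at $x$, then $d(n,t,\vec\nu)\in E_\eta(x)$ iff some condition over $x$ of type $t$ which respects $\vec\nu$ verifies $(\eta,n)$.
\item[(R2)] If $\eta=\zeta+1$, then $d'(n,t)\in E_\eta(x)$ iff some condition over $x$ of type $t$ verifies $(\zeta,n)$.
\end{itemize}
\end{definition}

The next lemma is the main calculation. In it, and later, a tuple of reals may stand for the set of its coordinates.

\begin{lemma}\label{key}
Let $x$ be good for a ramification, let $u$ have rank $\eta$, and let $r=(s,B,P)$ be a condition over $x$.
\begin{itemize}
\item[(i)] Suppose $Z\subseteq P$, the ranks in $Z$ are $\geq\eta$, and those in $P\setminus Z$ are $\leq\eta$. If an extension of $r^Z$ verifies $u$, then so does an extension of $r$.
\item[(ii)] If $r$ refutes $u$, and the ranks in $Z\subseteq P$ are $\geq\eta$, then $r^Z$ refutes $u$.
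\item[(iii)] For each finite list $\vec\mu$ of names of rank $\leq\eta$, each clopen $K$ and each clopen $H\subseteq K^k$, there is a formula $u^{*}=u^{*}(s,\vec\mu,H)$ of rank $\eta$, independent of $x$, such that if $\vec\mu$ is legal at $x$ with values outside $K$, then
$$x\models u^{*}\ \Longleftrightarrow\ \mbox{for no $B'\in H$ does $(s,B',\vec\mu(x))$ refute $u$.}$$
Its support depends only on $\vec\mu$ and the support of $u$. These being fixed, its index is recursive in the remaining data. Also, the set of $B'\in K^k$ such that $(s,B',\vec\mu(x))$ refutes $u$ is closed.
\item[(iv)] If $r$ refutes $u$, and $Z$ is a finite set of reals none of which has a rank $\leq\eta$, then $(s,B',P)$ refutes $u$ for some $B'$ disjoint from $P\cup Z$.
\end{itemize}
\end{lemma}
\pf By simultaneous induction on $\eta$.

(i) Let $r'=(s',B',P')\leq r^Z$ verify $u$. Finitely many refutations by $r'$, of formulae $u_i$ of rank below $\eta$, account for its verifying $u$ and the atoms demanded by the new entries on $P\setminus Z$. By (iv) choose $B_i$ disjoint from $P'\cup Z$ so that $(s',B_i,P')$ refutes $u_i$. Then $(s',B\cup\bigcup_iB_i,P'\cup Z)$ is a condition refuting every $u_i$, so it verifies $u$ and those atoms. It extends $r$, as no new entry lies on a member of $B\cup Z$.

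(ii) Let $Z_0$ be the set of members of $Z$ of rank $\eta$. By (i), $(r\res\eta)^{Z_0}$ refutes $u$, and $r^Z$ extends this condition.

(iii) Let $u=(F,W)$, and let $r_0=(s,B_0,P_0)$ with $P_0=\vec\mu(x)$ and $B_0\in K^k$. Let $\vec\nu$ be the top list for $\eta$ consisting of the names in $\vec\mu$ of rank $\eta-1$. We claim that $r_0$ has an extension verifying $u$ iff there are a type $t=(s',K')$ and $D\in W$ such that:
\begin{itemize}
\item[(1)] $s\subseteq s'$, $B_0\subseteq K'$, $P_0\cap K'=\emp$, and no new entry lies on a member of $B_0$;
\item[(2)] each atom that is in $D$, or is demanded by a new entry on a member of $P_0$, is verified by some condition of type $t$, and by one respecting $\vec\nu$ if the atom has rank $\eta$.
\end{itemize}
Given these, take the union of $(s',B_0,P_0)$ with the finitely many conditions in (2). It extends $r_0$ and verifies $u$. Conversely let $r'\leq r_0$ verify $u$. Let $Z$ be the set of its protected reals of rank $\eta-1$ that are not in $P_0$. By (ii), $(r')^Z$ refutes every formula of rank below $\eta$ that $r'$ does. So it verifies every atom of rank $\leq\eta$ that $r'$ does, and it respects $\vec\nu$. Any type of $(r')^Z$ will serve as $t$. This proves the claim.

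Let $F^{*}$ consist of the members of $F$, the ranks of the names in $\vec\mu$, and the successors of those of these ordinals which are below $\eta$. For fixed $t$ and $D$, the requirement on $B_0$ is that it belong to a clopen set computable from $s$ and $t$. The rest is expressed by a formula with support $F^{*}$, because of (R1) and (R2). Indeed `$\mu(x)\notin K'$' says that $\mu$ enumerates a string whose neighbourhood misses $K'$; and for each new entry $(\sigma,n)$ and each $\mu$ we say that either $\mu$ enumerates a string incompatible with $\sigma$, or the corresponding atom is verified as in (2). Closedness follows. By compactness we may let $u^{*}$ say that there are finitely many pairs $(t,D)$ whose formulae hold and whose clopen sets cover $H$.

(iv) Let $r$ have type $(s,K)$, let $k=|B|$, and let $X$ be the nonempty set of $B'\in K^k$ such that $(s,B',P)$ refutes $u$. Suppose that a clopen $H\subseteq K^k$ meets $X$, that $i<k$, and that $z\in Z$. If every $B'\in H\cap X$ had $B'_i=z$, then
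$$\sigma\prec z\ \Longleftrightarrow\ \{B'\in H\mid\sigma\not\prec B'_i\}\cap X=\emp.$$
By (iii), applied to $r\res\eta$, we should have $z\leq_eE_{F^{*}}(x)$, and so $\rk_x(z)\leq\eta$ by goodness. Hence $H$ has a clopen subset which meets $X$ and on which $B'_i\neq z$. Starting from $K^k$, shrink in this way for each pair $(i,z)$. \qed

\begin{theorem}\label{exist}
If $h$ is $\infty$-Borel, there are a ramification of limit length and an ordinal $\delta$ with $h(y)\leq_eE_\delta(y)$ for all $y$.
\end{theorem}
\pf We show that a ramification of length $\eta$ can be extended canonically by an $E_\eta$ whose atoms recursively list a given $\omega$-sequence of $\T_\eta$-open sets. That suffices. Concatenate sequences witnessing that the sets $\{y\mid\sigma\prec h(y)\}$ are $\infty$-Borel, obtaining $\langle A_\eta\mid\eta<\delta\rangle$. At stage $\eta<\delta$ include $A_\eta$, which is $\T_\eta$-open since the earlier ones are by then clopen. At stage $\delta$ include the sets $\{y\mid\sigma\prec h(y)\}$, and continue to $\delta+\omega$.

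We first check that the sets called for by the definitions are $\T_\eta$-open. This is clear for (H3). For (H2), if $O$ is open then by continuity there is an open set whose trace on the domain of $\Phi_e$ is $\Phi_e^{-1}O$.

For (H4), let $\eta=\zeta+1$ and let $\nu$ have rank $\zeta$. That $\nu$ enumerates a string of each length, and no two incompatible strings, is a $\T_\eta$-closed condition. Granted this, $\nu$ is legal iff for every name $\mu$ of rank $\xi<\zeta$, either $\nu$ enumerates a string that $\mu$ does not, or the two enumerate incompatible strings. By (H3) this clause for $\mu$ is a formula with support $\{\xi+1,\zeta\}$, so it is $\T_\eta$-clopen. Thus $L_\nu$ is $\T_\eta$-closed.

For (R1) and (R2), let $\zeta\leq\eta$, let $O$ be $\T_\zeta$-open, let $t=(s,K)$, and let $\vec\nu$ be a top list for $\eta$. Let $X$ be the set of $x$, good below $\eta$, at which $\vec\nu$ is legal. We claim that the following set is relatively $\T_\eta$-open in $X$:
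$$\{x\in X\mid\mbox{some condition over $x$ of type $t$, respecting $\vec\nu$, verifies $O$ at rank $\zeta$}\}.$$
Let $(s,B,P)$ witness that $x$ belongs to it, by way of $m$ and formulae $u_i$. Let $k=|B|$. Choose legal names $\vec\mu$ for $P$, taking those of rank $\eta-1$ from $\vec\nu$, and let $\vec\mu_i$ list those whose rank is at most that of $u_i$. Consider the $x'\succ x\res m$ such that
\begin{itemize}
\item the names in $\vec\mu$ but not in $\vec\nu$ are legal at $x'$;
\item no name in $\vec\mu$ enumerates at $x'$ a string whose neighbourhood is contained in $K$;
\item $x'\not\models u_i^{*}(s,\vec\mu_i,K^k)$ for each $i$.
\end{itemize}
These form a $\T_\eta$-neighbourhood of $x$. (For the first item use (H4): the names concerned have ranks $\xi$ with $\xi+1<\eta$.) If $x'\in X$ is in this neighbourhood, Lemma \ref{key}(iii) gives for each $i$ a condition over $x'$ of type $t$, respecting $\vec\nu$, which refutes $u_i$. Their union verifies $O$. This proves the claim. (R1) calls for the case $\zeta=\eta$. (R2) calls for the case $\zeta+1=\eta$ with $\vec\nu$ empty, since verification at rank $\zeta$ ignores protected reals of rank $\zeta$.

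Now identify $\omega$ with the closed terms of a recursive language, the same for every $\eta$. It has constants for the basic open sets, for the given sets, and for the sets called for by (H3), (H4) and (R2). It has unary function symbols for the operations on open sets called for by (H2) and (R1). Where only a trace has been specified, take the largest $\T_\eta$-open set with that trace; symbols that do not apply at $\eta$ yield $\emp$. Let $E_\eta(y)$ be the set of terms whose value contains $y$. \qed

\section{One generic step}

Fix a ramification of limit length $\theta$. In this section $x$ is good, and conditions and ranks are over $x$. By (F3) only countably many reals have a rank.

\begin{lemma}\label{dense}
Each of the following describes a dense set of conditions. Here $z$ is a real of rank $\eta$.
\begin{itemize}
\item[(D1)] The stem has length at least $m$, and a given formula $u$ is verified or refuted.
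\item[(D2)] Some finite variant of $z$ is protected.
\item[(D3)] Either $z$ is barred, or $(\eta,n)$ is refuted, or an entry $(\sigma,n)$ beyond position $m$ lies on $z$.
\item[(D4)] For a given name $\mu$ of rank $\zeta<\eta$, writing $u_\sigma$ for the formula `$\mu$ enumerates $\sigma$': either some $u_\sigma$ with $\sigma\not\prec z$ is verified, or some $u_\sigma$ with $\sigma\prec z$ is refuted.
\end{itemize}
There are only countably many such sets.
\end{lemma}
\pf Let $r=(s,B,P)$.

(D1) Stems can be lengthened by entries that lie on no member of $B\cup P$. Let $Z$ be the set of members of $P$ with rank above that of $u$. If an extension of $r^Z$ verifies $u$, use Lemma \ref{key}(i). Otherwise $r^Z$ refutes $u$. By Lemma \ref{key}(iv) so does $(s,B',P\setminus Z)$ for some $B'$ disjoint from $P$, and then so does $(s,B\cup B',P)\leq r$.

(D2) is clear. For (D3) we may suppose that $z\in P$, that $|s|>m$, and that $r$ verifies $(\eta,n)$. Choose $\sigma\prec z$ which is an initial segment of no other member of $B\cup P$, and let $r'$ result from appending $(\sigma,n)$ to $s$. Then $r'\leq r\res\zeta$ for every $\zeta<\eta$. So $r'$ refutes all formulae of rank below $\eta$ that $r$ does, and therefore verifies $(\eta,n)$. Hence $r'\leq r$.

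(D4) Suppose $r$ has no extension in the set. Let $Z$ be the set of members of $P$ of rank above $\zeta$. Let $r^Z=(s,B_0,P_0)$ have type $(s,K)$, and let $k=|B_0|$. We claim that
$$\sigma\prec z\ \Longleftrightarrow\ \mbox{for no $B'\in K^k$ does $(s,B',P_0)$ refute $u_\sigma$.}$$
If the right side holds, then by Lemma \ref{key}(i) an extension of $r$ verifies $u_\sigma$, so $\sigma\prec z$. If it fails, then by Lemma \ref{key}(iv) an extension of $r$ refutes $u_\sigma$, as in (D1), so $\sigma\not\prec z$. By Lemma \ref{key}(iii) and goodness $z$ has rank at most $\zeta$, a contradiction.

By Lemma \ref{key}(iii) the set of conditions refuting a given formula is determined by countably many closed sets, and so by a real. By (F3) there are countably many sets of this kind. Each set in (D1) or (D4) is a union of sets obtained by fixing a stem and intersecting finitely many of these, so it too is determined by a real. Apply (F3) again. The lists (D2) and (D3) are plainly countable. \qed

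A descending $\omega$-sequence of conditions is {\em generic} if it meets all these sets, and then the union $g$ of its stems is {\em generic over $x$}. By $DC$ every condition begins a generic sequence.

\begin{lemma}\label{truth}
If a descending sequence meets all the sets (D1) and has union of stems $g$, then a formula is true of $g\cat x$ iff some term of the sequence verifies it, and false iff some term refutes it.
\end{lemma}
\pf By induction on rank. A verified atom is true, by the induction hypothesis. If an atom is true, then by (H1) it holds throughout a basic neighbourhood of $g\cat x$. The finitely many formulae of lower rank whose failure helps to define this neighbourhood are eventually refuted, so the atom is eventually verified. The first equivalence follows. Each formula is eventually verified or refuted, and by Lemma \ref{persist} it cannot be both. \qed

\begin{lemma}\label{step}
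Let $g$ be generic over $x$ and $y=g\cat x$. If $z$ has rank $\eta$ over $x$, then $z$ has rank $\eta$ over $y$, and $z\oplus y\equiv_eE_\eta(y)$.
\end{lemma}
\pf By (H2), $z\oplus y\leq_eE_\eta(y)$. By (D4) and Lemma \ref{truth} the rank of $z$ does not drop. By (D2) some term of the generic sequence, with stem $s$, protects a finite variant $z^{*}$ of $z$. No term bars $z^{*}$. So by Definition \ref{forcing}(b), (D3) and Lemma \ref{truth},
$$E_\eta(y)=\{n\mid\mbox{some entry $(\sigma,n)$ of $g$ after $s$ lies on $z^{*}$}\}.$$
This set is r.e.\ in $z\oplus y$. \qed

\begin{lemma}\label{unranked}
If $z$ has no rank over $x$ and $\eta<\theta$, there is $y\geq_Tx$ with $E_\eta(y)\leq_ez\oplus y$.
\end{lemma}
\pf Let $r=(s,B,P)$ with $z\notin B$, and let one of the sets (D1) be given. Take $(s',B',P')\leq(s,B\cup\{z\},P)$ in it. That this condition is in the set, and verifies the atoms demanded by its new entries, depends on finitely many refutations. By Lemma \ref{key}(iv) these can be retained by some $(s',B\cup B'',P')$ with $z\notin B''$. So we can meet the set without barring $z$ or placing an entry on it.

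Meet all the sets (D1) in this way. Whenever a further atom $(\eta,n)$ has been verified, arrange to append an entry $(\sigma,n)$ which lies on $z$ and on no real mentioned in the current condition. By Lemma \ref{truth} the entries on $z$ enumerate $E_\eta(g\cat x)$. \qed

\section{A descending sequence of generic steps}

We keep the ramification of the last section.

\begin{theorem}\label{chain}
For every $a$ there are $y_0\geq_Ty_1\geq_T\cdots\geq_Ta$ such that for all $n$:
\begin{itemize}
\item[(i)] If $z$ has rank $\eta$ over $y_{n+1}$, then $z$ has rank $\eta$ over $y_n$, and $z\oplus y_n\equiv_eE_\eta(y_n)$.
\item[(ii)] If some real has rank $\eta$ over $y_n$, then some real has rank $\eta$ over $y_{n+1}$.
\end{itemize}
\end{theorem}

We shall have $y_n=S^ny$ for a single point $y$. By Lemma \ref{good} we may increase $a$ so that every member of $T_0=\{a\}\times(\omega^\omega)^\omega$ is good. For $x\in T_0$, say that a condition $r$ over $x$ {\em forces} $A\subseteq Y$ if $g\cat x\in A$ whenever $g$ comes from a generic sequence with a term below $r$. Put
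\begin{align*}
\Diamond A&=\{x\in T_0\mid g\cat x\in A\mbox{ for some $g$ generic over $x$}\},\\
\Box_tA&=\{x\in T_0\mid\mbox{some condition over $x$ of type $t$ forces $A$}\}.
\end{align*}
For a finite sequence $\vec t$ of types, $\Box_{\vec t}$ is the corresponding composition. The operation $\Diamond$ commutes with unions. The operations $\Box_t$ are monotone and, using Lemma \ref{persist},
$$\Box_t(A\cap B)=\Box_tA\cap\Box_tB,\qquad\Box_tA\subseteq\Diamond A,\qquad\Box_t\emp=\emp,\qquad\Box_tS^{-1}A\subseteq A.$$
Call $T\subseteq T_0$ {\em stable} if $g\cat x\in T$ whenever $x\in T$ and $g$ is generic over $x$. Then $T\subseteq\Box_{\vec t}\,T$ for all $\vec t$.

The following lemma is what allows the iteration: forcing a closed set of rank $\eta$ does not raise the rank.

\begin{lemma}\label{feller}
If $C\in\C_\eta$ and $j<\omega$, then $T_0\cap\Diamond^jC$ is a union of sets $T_0\cap C'$ with $C'\in\C_\eta$, each contained in some $\Box_{\vec t}\,C$.
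\end{lemma}
\pf By induction it suffices to take $j=1$. Let $C$ be the set where $u$ fails; we may assume that $u$ has rank $\eta$. By Lemma \ref{truth}, $x\in\Diamond C$ iff some condition over $x$ refutes $u$, and any such condition forces $C$. By Lemma \ref{key}(ii) we may take its protected reals to have ranks below $\eta$. For a type $t=(s,K)$, a number $k$, and names $\vec\mu$ of rank below $\eta$, let $C'$ be the set of $x$ such that $\vec\mu$ is legal at $x$ with values outside $K$, and $x\not\models u^{*}(s,\vec\mu,K^k)$. By (H4), $C'\in\C_\eta$. By Lemma \ref{key}(iii), $T_0\cap C'\subseteq\Box_tC$, and these sets cover $\Diamond C$. \qed

Define $T_\eta$ for $\eta\leq\theta$ by recursion, taking intersections at limits. We always give $T_\eta$ the topology $\T_\eta$. Say that $C\in\C_\eta$ is {\em discarded at $\eta$} if $T_\eta\cap\Diamond^jC$ is meagre in $T_\eta$ for every $j\geq0$. Let $T_{\eta+1}$ result from $T_\eta$ by removing all the sets discarded at $\eta$.

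\begin{lemma}\label{tower}
For each $\eta\leq\theta$:
\begin{itemize}
\item[(a)] $T_\eta$ is a nonempty Polish space, and is dense in $T_\zeta$ for every $\zeta<\eta$.
\item[(b)] $T_\eta$ is stable.
\item[(c)] If $U$ is $\T_\eta$-open and meets $T_\eta$, then $T_\eta\subseteq\Box_{\vec t}\,U$ for some $\vec t$.
\end{itemize}
\end{lemma}
\pf By induction. At $\eta=0$ only (c) needs comment. A basic open subset of $T_0$ prescribes stems $s_0,\ldots,s_j$ for the first few coordinates $g_i$, and we use the types $(s_0,\emp),\ldots,(s_j,\emp)$ in turn.

{\em Successor stages.} The members of $\C_\eta$ have closed traces on $T_\eta$, and by (F3) there are countably many such traces. The discarded ones are nowhere dense. So $T_{\eta+1}$ is a dense $G_\delta$ subset of $T_\eta$, and its topology is obtained by declaring countably many closed sets open. This gives (a) (see \cite[13.2, 13.3]{Ke}).

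For (b), let $x\in T_{\eta+1}$ and let $g$ be generic over $x$. Then $g\cat x\in T_\eta$. If $g\cat x$ lay in a discarded $C$, Lemma \ref{feller} would give $C'\in\C_\eta$ with $x\in T_0\cap C'\subseteq\Diamond C$. But then $C'$ is discarded too.

For (c) we may assume $U=C\in\C_\eta$. As $C$ is not discarded, some $T_\eta\cap\Diamond^jC$ is nonmeagre. By Lemma \ref{feller} this is a countable union of closed subsets of $T_\eta$, each inside some $\Box_{\vec t}\,C$. One of them has interior, so $\emp\neq V\cap T_\eta\subseteq\Box_{\vec t}\,C$ for some $\vec t$ and some $\T_\eta$-open $V$. By (b) and (c) at $\eta$ there is $\vec v$ with
$$T_\eta\subseteq\Box_{\vec v}\,(V\cap T_\eta)\subseteq\Box_{\vec v}\,\Box_{\vec t}\,C.$$

{\em Limit stages.} Here (b) is immediate. So is (c), since a basic $\T_\eta$-open set is $\T_\zeta$-open for some $\zeta<\eta$. We prove (a).

If $\eta=\sup_i\eta_i$ has cofinality $\omega$, then $T_\eta$ is the inverse limit of the Polish spaces $T_{\eta_i}$ under continuous maps with dense range. It is therefore Polish, and it is dense in each of them by the Mittag-Leffler theorem. (Choose decreasing nonempty open sets $U_i\subseteq T_{\eta_i}$ so that, for all $l\leq i$, the set $U_{i+1}$ has diameter below $2^{-i}$ and closure inside $U_l$ for a complete metric on $T_{\eta_l}$. They have a common point.)

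Suppose $\eta$ has uncountable cofinality. We show that the spaces $T_\zeta$ are eventually constant below $\eta$. For $C\in\bigcup_{\zeta<\eta}\C_\zeta$ let
$$\tau(C)=\{\vec t\mid T_\xi\subseteq\Box_{\vec t}\,C\mbox{ for some }\xi<\eta\}.$$
If $C,C'\in\C_\zeta$ and $\tau(C)=\tau(C')$, then $C$ and $C'$ agree on $T_{\zeta+1}$. For otherwise, say, $C\setminus C'$ meets $T_{\zeta+1}$, and (c) gives $\vec t$ with $T_{\zeta+1}\subseteq\Box_{\vec t}\,(C\setminus C')$. Then $\vec t\in\tau(C)=\tau(C')$, so that $T_\xi\subseteq\Box_{\vec t}\,\emp=\emp$ for large $\xi<\eta$, which is false.

By (F3), $\tau$ takes countably many values. All are taken on $\bigcup_{\zeta<\eta_0}\C_\zeta$ for some $\eta_0<\eta$. It follows that $\T_\zeta$ and $\T_{\eta_0}$ agree on $T_\zeta$ whenever $\eta_0\leq\zeta\leq\eta$. If $\eta_0\leq\zeta<\eta$ and $T_{\zeta+1}\neq T_\zeta$, let $C$ be the first set discarded at $\zeta$ which meets $T_\zeta$, and let $X_\zeta$ be the closure of $C\cap T_\zeta$ in $T_{\eta_0}$. Then $X_\zeta\cap T_\zeta=C\cap T_\zeta$, so $X_\zeta$ meets $T_\zeta$ and misses $T_{\zeta+1}$. These closed sets are distinct. By (F3) there are countably many such $\zeta$, so they are bounded below $\eta$. \qed

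\noindent Proof of Theorem \ref{chain}: Let $T=T_\theta$. Since $T$ is stable, the sequence $\vec t$ in Lemma \ref{tower}(c) can be taken as long as we please. Recall that $S$ is $\T_\theta$-continuous.

For a name $\nu$ of rank $\eta$, let $N_\nu$ be the set of $y$ such that $\nu$ is legal at $Sy$ but the conclusion of Lemma \ref{step} fails for $y$ and $z=\nu(Sy)$. By that lemma $\Diamond N_\nu=\emp$. By (H2) there is a name $\nu'$ of rank $\eta$ which enumerates at $y$ whatever $\nu$ enumerates at $Sy$, and $z$ has rank $\eta$ over $y$ iff $y\in L_{\nu'}$. So by (H2)--(H4), membership of $y$ in $N_\nu$ is a fixed arithmetical property of the set $E_{\eta+1}(y)$. By (H3), each finite Turing jump of this set is many-one reducible to some $E_{\eta+k}(y)$, uniformly in $y$. As $\theta$ is a limit, $N_\nu$ is $\T_\theta$-open.

Now $\Box_{\vec t}\,S^{-n}N_\nu=\emp$ whenever $\vec t$ has length greater than $n$. By Lemma \ref{tower}(c), $S^{-n}N_\nu$ misses $T$. Thus (i) holds of $y_n=S^ny$ for {\em every} $y\in T$.

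For (ii), let $A$ and $U$ be open sets meeting $T$, and let $x\in A\cap T$. Then $x\in\Box_{\vec t}\,(U\cap T)$ for some $\vec t$ of length $j\geq1$, so $x=S^jy$ for some $y\in U\cap T$. Hence $\bigcup_{j\geq1}S^{-j}A$ has dense open trace on $T$. As $A$ ranges over those sets $S^{-n}L_\nu$ which meet $T$, there are countably many such traces, by (F3). Choose $y\in T$ in all of them. If $y_n\in L_\nu$, then $y_{n+j}\in L_\nu$ for some $j\geq1$. By (i) the real $\nu(y_{n+j})$ keeps its rank over $y_{n+1}$. \qed

\section{The canonical hierarchy}

All ramifications from now on have limit length.

\begin{definition}
Let $\langle\eta_\alpha(x)\mid\alpha<\lambda(x)\rangle$ list in increasing order the ordinals which are ranks of reals over $x$. For $\gamma\leq\lambda(x)$, the {\em level} $P_\gamma(x)$ is the set of reals whose rank is $\eta_\alpha(x)$ for some $\alpha<\gamma$.
\end{definition}

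These notions depend only on the degree of $x$.

\begin{theorem}\label{levels}
For any ramification the following hold on a cone.
\begin{itemize}
\item[(i)] For each $\alpha<\lambda(x)$, the set $E_{\eta_\alpha(x)}(x)$ is enumeration equivalent to a real. If $\dg_\alpha(x)$ is its Turing degree, then $P_{\alpha+1}(x)$ is the set of reals recursive in $\dg_\alpha(x)$. These degrees strictly increase with $\alpha$.
\item[(ii)] If $\M$ is a given monotone operator, all members of $\M(x)$ having a rank over $x$ on a cone, then $\M(x)=P_{\gamma(x)}(x)$ for some $\gamma(x)$.
\end{itemize}
\end{theorem}
\pf Both conclusions are degree invariant, so by (F1) it is enough to obtain them cofinally. Take a sequence from Theorem \ref{chain} above any sufficiently large $a$.

If $\eta$ is the rank of a real over $y_n$, then $E_\eta(y_n)\equiv_ez\oplus y_n$ for some $z$ of rank $\eta$ over $y_{n+1}$. By Lemma \ref{good}, the reals recursive in $z\oplus y_n$ are exactly those of rank at most $\eta$ over $y_n$. This gives (i).

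For (ii) let
$$\rho_n=\sup\{\rk_{y_n}(z)+1\mid z\in\M(y_n)\}.$$
Since $\M(y_{n+1})\subseteq\M(y_n)$ and ranks are preserved, $\rho_{n+1}\leq\rho_n$. Choose $n$ with $\rho_{n+1}=\rho_n$. If $w$ has rank below $\rho_n$ over $y_n$, there is $z\in\M(y_{n+1})$ whose rank over $y_{n+1}$ is at least as large. Then $w\leq_Tz\oplus y_n$, and so $w\in\M(y_n)$. Thus $\M(y_n)$ is the set of all reals of rank below $\rho_n$, which is a level. \qed

\begin{theorem}\label{main}
Every proper monotone operator is, on a cone, a level $P_{\gamma(x)}(x)$ of a ramification.
\end{theorem}
\pf Let $h$ witness that $\M$ is proper, and take a ramification and $\delta$ from Theorem \ref{exist}. Let $x$ be good and of sufficiently high degree. If some $z\in\M(x)$ had no rank, Lemma \ref{unranked} would give $y\geq_Tx$ with $h(y)\leq_eE_\delta(y)\leq_ez\oplus y$. Then $h(y)\in\M(y)$, a contradiction. So Theorem \ref{levels}(ii) applies. \qed

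\begin{theorem}\label{steel}
Every order preserving $\infty$-Borel function agrees in degree, on a cone, with a uniformly invariant function.
\end{theorem}
\pf By the theorem of Lutz and Siskind \cite{LS}, proved in $ZF+AD+DC_{\mathbb{R}}$, an order preserving $f$ either has constant degree on a cone or satisfies $x\leq_Tf(x)$ on a cone. In the first case there is nothing to prove.

In the second, take a ramification from Theorem \ref{exist} with $h=f$, and let $\eta(x)=\rk_x(f(x))$. This ordinal is degree invariant. By Theorem \ref{levels}, applied to the operator of Examples (I),
$$f(x)\equiv_eE_{\eta(x)}(x)\quad\mbox{on a cone.}$$
By (F2) there are indices $i,j$, a real $b$ and a map $\pi$ with $\pi(x)\equiv_Tx\oplus b$ uniformly, such that for all $v$ in the range of $\pi$,
$$f(v)=\Psi_i(E_{\eta(v)}(v))\qquad\mbox{and}\qquad E_{\eta(v)}(v)=\Psi_j(f(v)).$$
Let $f^{*}=f\circ\pi$. Then $f^{*}(x)\equiv_Tf(x)$ for $x\geq_Tb$. Suppose we are given indices for $x\equiv_Ty$. From them we compute $e$ with $\pi(y)=\Phi_e(\pi(x))$. As $\pi(x)\equiv_T\pi(y)$, the two points have the same ordinal $\eta$. From $f^{*}(x)$ we enumerate $E_\eta(\pi(x))$ using $\Psi_j$, then $E_\eta(\pi(y))$ using $c(e,\cdot)$, and then $f^{*}(y)$ using $\Psi_i$. This is a Turing reduction whose index depends only on $e$. The reverse reduction is found in the same way. \qed

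We next show that the levels do not depend on the ramification.

\begin{lemma}\label{op}
If $\alpha(x)<\lambda(x)$ is degree invariant, then $x\mapsto\dg_{\alpha(x)}(x)$ is order preserving on a cone.
\end{lemma}
\pf Put $\eta(x)=\eta_{\alpha(x)}(x)$ and $m(x)=\min\{\eta(y)\mid y\geq_Tx\}$. Any $y$ attaining this minimum has $\eta(y)=m(y)$, so $\eta=m$ on a cone. For $x\leq_Ty$ in a suitable cone we thus have $\eta(x)\leq\eta(y)$, and by (H2) and Lemma \ref{good},
$E_{\eta(x)}(x)\leq_eE_{\eta(x)}(y)\leq_eE_{\eta(y)}(y)$. \qed

\begin{theorem}\label{unique}
On a cone, $\dg_0(x)$ is the degree of $x$, and $\dg_{\alpha+1}(x)=\dg_\alpha(x)'$ for all $\alpha<\lambda(x)$. Given two ramifications, on a cone one of their two sequences of degrees is an initial segment of the other.
\end{theorem}
\pf By Theorem \ref{levels}, an order preserving function above the identity whose values have ranks is, on a cone, equal in degree to some $\dg_{\beta(x)}(x)$. Applying this to the identity gives the first claim.

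By (H3) the jump of a real with a rank has a rank, so $\lambda(x)$ is a limit. If the second claim fails, it fails on a cone at a least $\alpha=\alpha(x)$. By Lemma \ref{op} and the previous paragraph, $\dg_\alpha(x)'=\dg_\beta(x)$ for some $\beta>\alpha$. On the other hand $\dg_{\alpha+1}(x)\not\leq\dg_\alpha(x)$, so by Lemma \ref{wadge} the set $E_{\eta_\alpha(x)}(x)^{-}$ is r.e.\ in $\dg_{\alpha+1}(x)$. Its complement is a complete r.e.\ set relative to $\dg_\alpha(x)$. Hence $\dg_\alpha(x)'\leq\dg_{\alpha+1}(x)$, and equality follows.

Suppose that on a cone the sequences $\dg_\alpha(x)$ and $\mathbf{e}_\alpha(x)$ of two ramifications first disagree at $\alpha=\alpha(x)$. Lemma \ref{wadge}, applied to both families together, shows that $\dg_\alpha(x)$ and $\mathbf{e}_\alpha(x)$ are comparable. Say $\mathbf{e}_\alpha(x)<\dg_\alpha(x)$ on a cone. By Lemma \ref{op} and the first paragraph, $\mathbf{e}_\alpha(x)=\dg_\beta(x)=\mathbf{e}_\beta(x)$ for some $\beta<\alpha$, which is absurd. \qed

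\begin{theorem}\label{PR}
Let $J$ be order preserving and $\infty$-Borel, with $x\leq_TJ(x)$ on a cone. Take a ramification in which each $J(x)$ has a rank over $x$. Then for $x$ in a cone, $J(x)$ has degree $\dg_{\alpha(x)}(x)$ for some $\alpha(x)$, and for every real $z$:
$$z\notin P_{\alpha(x)}(x)\ \Longleftrightarrow\ \exists y\geq_Tx\ \ J(y)\leq_Tz\oplus y.$$
\end{theorem}
\pf The first assertion is from Theorem \ref{levels}. Let $\M(x)$ be the set of $z$ for which the right hand side fails. This is a monotone operator, and $J(x)\notin\M(x)$. If $z$ has no rank over $x$ we should like to apply Lemma \ref{unranked}, so we first use the ramification of Theorem \ref{exist} for $h=J$. By Theorem \ref{unique} this changes neither $\alpha(x)$ nor $P_{\alpha(x)}(x)$ on a cone. The proof of Theorem \ref{main} now shows that $\M(x)=P_{\gamma(x)}(x)$ on a cone, necessarily with $\gamma(x)\leq\alpha(x)$.

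Suppose $\gamma(x)<\alpha(x)$ on a cone. Take $x$ of sufficiently high degree and $z\in\dg_{\gamma(x)}(x)$. By Lemma \ref{op}, for every $y\geq_Tx$ the real $z\oplus y$ is recursive in $\dg_{\gamma(y)}(y)$, and so does not compute $J(y)$. Thus $z\in\M(x)=P_{\gamma(x)}(x)$, a contradiction. \qed

Pointclass jumps are order preserving. So by Becker's theorem \cite{B}, under $AD^{+}$ this covers every jump operator.

\section{Spector classes and ramified analysis: some conclusions}

Assume now that all sets are $\infty$-Borel. Let $\Gamma$ be a Spector pointclass (\cite[4C]{Mo}), with self-dual part $\Delta$. Let $J_\Gamma(x)$ be the complete $\Gamma(x)$ set of integers, obtained from a universal set in the usual way. For such classes the exceptional reals of Theorem \ref{PR} can be described without mention of ramifications.

\begin{corollary}\label{spector}
For $x$ in a cone, and every real $z$,
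$$z\notin\Delta(x)\ \Longleftrightarrow\ \exists y\geq_Tx\ \ J_\Gamma(y)\leq_Tz\oplus y.$$
\end{corollary}
\pf If $z\in\Delta(x)$ and $y\geq_Tx$, then $z\oplus y\in\Delta(y)$, so it does not compute $J_\Gamma(y)$. For the converse it suffices, by Theorem \ref{PR}, to show that each real $w$ of degree $\dg_\beta(x)$ with $\beta<\alpha(x)$ is in $\Delta(x)$. Both $J_\Gamma$ and its complement are uniform operators, and a real enumeration reducible to either at $x$ is in $\Delta(x)$. Apply Lemma \ref{wadge} to these two together with the $E_\eta$. If $w\notin\Delta(x)$, the second alternative of that lemma holds both times. Then $J_\Gamma(x)$ and its complement are r.e.\ in $w$, contrary to $\beta<\alpha(x)$. \qed

This applies to every $\Sigma^1_{2n+2}$ and $\Pi^1_{2n+1}$, and to the game quantifier classes $\Game\Sigma^0_n$ considered in \cite{W}.

Let the {\em height} of a set of reals be the supremum of the order types of the wellorders that it codes.

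\begin{corollary}\label{height}
Let $\M$ and $\mathcal{N}$ be proper monotone operators whose values are closed under hyperjump. On a cone, $\M(x)\subseteq\mathcal{N}(x)$ iff the height of $\M(x)$ is at most that of $\mathcal{N}(x)$.
\end{corollary}
\pf Join the two witnesses to properness. Then on a cone both sets are levels of one ramification. If they differ, the larger contains a real $w$ computing every member of the smaller. The smaller then has height at most $\omega_1^w$, while the larger contains the hyperjump of $w$. \qed

Welch asks when $\Gamma\prec\Gamma'$ makes the minimal model $P^\Gamma$ a proper part of $P^{\Gamma'}$. Let $P^\Gamma(x)$ be the intersection of the $\beta$-models of analysis that contain $x$ and are closed under $J_\Gamma$. This is a monotone operator. It is proper, since $L[J_\Gamma,x]$ contains such a model which is countable there, and so has a least real outside $P^\Gamma(x)$. So on a cone the inclusion is proper exactly when the heights differ.\medskip

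Moral: on a cone, the choice of logic decides how far the ramified hierarchy is continued, but neither the levels it passes through nor their order. Nothing new is obtained by giving up logics for arbitrary proper monotone notions of definability.\medskip

Some questions remain. Our results concern a cone, and do not settle the lightface questions of \cite{W}.\medskip

{\em Question: For which Spector classes does Corollary \ref{spector} hold with $x$ recursive?}\medskip

We used $\infty$-Borel codes only to bring a given function into a ramification.\medskip

{\em Question: Is Theorem \ref{steel}, for all order preserving functions, provable in $ZF+DC+AD$?}\medskip

Finally, by Theorem \ref{steel}, the full conjecture of Steel would follow under $AD^{+}$ from a positive answer to the following.\medskip

{\em Question: Is every degree invariant function order preserving on a cone?}

\end{document}
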